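\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\op}{\mathsf{op}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\can}{\mathsf{can}}
\newcommand{\per}{\mathsf{Perf}\,}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\THH}{\mathsf{THH}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\TP}{\mathsf{TP}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ainf}{\mathbf A_{\inf}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
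\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}

\title{Integral Hirzebruch-Riemann-Roch theorem for DG algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Euler classes and integrality}
A DG algebra $A$ over a field $k$ is \emph{proper} if its total cohomology is finite dimensional, and \emph{smooth} if it is perfect as a bimodule. Smooth projective varieties supply the basic examples. It is an open question \cite{Or} whether the category $\per A$ of perfect modules over a smooth proper $A$ always embeds into the derived category of such a variety.

Shklyarov \cite{Sh} developed a Riemann-Roch formalism which needs no such embedding. It consists of Euler classes $\eu(M)\in\HH_0(A)$ of perfect modules, an isomorphism ${}^\vee:\HH_\bullet(A)\to\HH_\bullet(A^\op)$, and a pairing
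$$
\langle a,b\rangle=\int a\wedge b,\qquad a\in\HH_n(A),\quad b\in\HH_{-n}(A^\op).
$$
Put $(a,b)=\langle a,b^\vee\rangle$. For smooth proper $A$, Theorems 3 and 4 of \cite{Sh} say that the form $(\,,\,)$ on $\HH_\bullet(A)$ is non-degenerate and satisfies the Hirzebruch-Riemann-Roch (HRR) formula
\begin{equation}\label{hrr}
\chi(M,N)=(\eu(N),\eu(M)).
\end{equation}

The left-hand side is an integer, whereas the right-hand side is computed in a vector space over $k$. For complex varieties, topology supplies a lattice in which the computation really takes place. For DG algebras, such a lattice is predicted by noncommutative Hodge theory \cite{KKP} and Blanc's lattice conjecture \cite{Bl}, which is open. Formula (\ref{hrr}) itself controls Euler classes only modulo numerical equivalence. In particular, it does not say whether the set
$$
\Lambda(A)=\{\eu(M)\mid M\in\per A\}\subset\HH_0(A),
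$$
which is a subgroup, is finitely generated, or even of finite rank.

\subsection{Main results}
Let $k$ be a field of characteristic zero and $A$ an arbitrary smooth proper DG algebra over $k$.

\medskip
\begin{quote}
{\bf Theorem 1.} \emph{The group $\Lambda(A)$ is free abelian of finite rank, and the map $\Lambda(A)\otimes_\Z k\to\HH_0(A)$ is injective.}
\end{quote}
\medskip

The Lefschetz formula of \cite{Lu} shows that the difference of the traces of an endofunctor on $\HH_\ev$ and $\HH_\od$ is an integer. We prove that each of the two traces is an integer.

\medskip
\begin{quote}
{\bf Theorem 2.} \emph{The characteristic polynomials of any DG endofunctor of $\per A$ on $\HH_\ev(A)$ and on $\HH_\od(A)$ belong to $\Z[t]$. The operators on $\HH_\bullet(A)$ induced by autoequivalences form a group which embeds into $GL_N(\Z)$ for some $N$.}
\end{quote}
\medskip

Our main result is that both the HRR formula and the non-degeneracy of the pairing hold over a ring of algebraic integers, with no primes inverted.

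\medskip
\begin{quote}
{\bf Theorem 3.} \emph{Let $k$ be algebraically closed. There exist the ring of integers $\fo\subset k$ of a number field and a finitely generated graded $\fo$-submodule $H\subset\HH_\bullet(A)$, with $H\otimes_\fo k=\HH_\bullet(A)$, such that:}

\emph{(1) $H$ contains the Euler classes of all perfect modules and is preserved by all DG endofunctors of $\per A$;}

\emph{(2) the form $\int a\wedge b^\vee$ is $\fo$-valued on $H$ and identifies $H$ with $\Hom_\fo(H,\fo)$.}

\emph{For finitely many smooth proper DG algebras, the lattices can be chosen over the same $\fo$ and so that all DG functors between the perfect categories respect them.}
\end{quote}
\medskip

Section \ref{examples} shows that smoothness cannot be dropped and that $\fo$ cannot be replaced by $\Z$. We do not prove the lattice conjecture. The lattice $H$ is not canonical, we do not make it compatible with tensor products, and we say nothing about topological $K$-theory.

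The proof has two parts. In Section \ref{rat} we reduce modulo large primes and show that the numbers in question are rational. In Section \ref{den} we bound their denominators at \emph{every} prime $p$. A smooth model of $A$ over a $p$-adic ring need not be available, and a perfect module over the generic fibre need not extend to a given model. We therefore move a Hochschild class through the fixed points of $\THH$ for the groups $C_{p^r}$, using the Frobenius. A fixed module has denominators of valuation $O(r/p^r)$ at level $r$, while the cost of going from one level to the next is summable and independent of the module. The key point is Proposition \ref{shrink}, by which shrinking a model nearly kills the obstruction to this step.

\subsection{Other viewpoints on integrality}
Finite generation modulo numerical equivalence is known; see \cite{Ta} and the references there. For admissible subcategories of derived categories of smooth projective complex varieties, integral or rational structures are inherited from topology \cite{Pe,Po}.

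The closest earlier work for arbitrary $A$ is by Matsumoto \cite{Mat}. Using the refined invariants of Efimov and Scholze \cite{Ef,MW}, he attaches to a smooth proper category over a $p$-adic field a de Rham Galois representation, with a Hodge-Tate decomposition in terms of Hochschild homology. Some bound at one given prime can presumably be extracted from his construction. The theorems above are global: they also require rationality, and a bound which is trivial at almost all primes. We do not use the results of \cite{Ef,Mat,MW}, but Section \ref{den} shares two ideas with them. One is to reach the generic fibre by discarding $\Z/p^n$-linear categories. The other is to travel by the Frobenius along the divisors $\varphi^r(\xi)=0$.

The Cartier map of Section \ref{rat} is a version of those of Kaledin \cite{Ka} and Mathew \cite{Ma}. Deducing rationality from invariance under almost all Frobenius maps goes back to Zalesskii \cite{Za} and Ogus \cite{Og}. Lemma \ref{torsion} adapts an argument of Bhatt, Clausen and Mathew \cite{BCM}. The midpoint of two lattices, used in Section \ref{uni}, is a classical device; see \cite{Se}.

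\section{Hochschild homology and its topological refinement}

Gradings are homological, tensor products are derived, and $X/a$ denotes a cofibre. A spectrum is $j$-connective if its homotopy vanishes in degrees $<j$. Functors between DG categories are taken in the homotopy-theoretic sense of \cite{To1}.

\subsection{The pairing}
Let $A$ be smooth and proper over $k$. Denote by $E(A)$ the ring of operators on $\HH_\bullet(A)$ induced by endofunctors of $\per A$. Every endofunctor has the form $-\otimes_AX$ with $X\in\per(A^\op\otimes A)$, and it acts by convolution with $\eu(X)$ \cite[Theorem 3.4]{Sh}. Hence there is a surjection of abelian groups
\begin{equation}\label{conv}
\Lambda(A^\op\otimes A)\longrightarrow E(A).
\end{equation}

\begin{lemma}\label{adj}
For every $f\in E(A)$ there is $f^*\in E(A)$ with $(fa,b)=(a,f^*b)$. There is a unit $\sigma\in E(A)$ with $(b,a)=(-1)^n(\sigma a,b)$ for $a\in\HH_n(A)$.
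\end{lemma}

Indeed, let $\cC=\per A$. The number $(a,b)$ is the image of $a\otimes b^\vee$ under the functor $\cC\otimes\cC^\op\to\per k$, $(N,M)\mapsto\Hom(M,N)$. The map ${}^\vee$ is the reflection of the cyclic bar construction, so it is natural, involutive and compatible with the K\"unneth map. Every endofunctor of $\cC$ has a left adjoint, and this adjoint induces $f^*$.

Let $S$ be the Serre functor and $\sigma=\HH(S)$. The functor $(N,M)\mapsto\Hom(M,SN)=\Hom(N,M)^*$ sends $a\otimes b^\vee$ to $(\sigma a,b)$. It is also the opposite of the functor $\Hom$ on $\cC^\op\otimes\cC$, which sends $a^\vee\otimes b$ to $(-1)^n(b,a)$. So the two numbers agree. Finally, $\sigma$ is a unit because $S$ is an equivalence. \qed

\subsection{Topological Hochschild homology}
We use the following standard facts \cite{BGT,NS}; see also \cite[Section 2]{Ma}. For a commutative ring $R$, $\THH$ is a symmetric monoidal functor from $R$-linear DG categories to $\THH(R)$-modules in cyclotomic spectra, and $\HH(-/R)=\THH(-)\otimes_{\THH(R)}R$. Non-connective $K$-theory is localizing, commutes with filtered colimits, and has a multiplicative trace map to $\TC$. When a prime $p$ is fixed, we write $T(-)=\THH(-)^\wedge_p$.

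Let $V$ be the ring of integers of a finite extension of $\Q_p$. By \cite{LM}, $\pi_0T(V)=V$ and the groups $\pi_iT(V)$, $i>0$, are finite. If $V$ is unramified, they vanish for $0<i<2p-1$.

\begin{lemma}\label{lift}
Let $\cA$ be a DG algebra over $V$.

(1) For $y\in\HH_0(\cA/V)$, the image of some $p^ay$ in $\pi_0\HH(\cA/V)^\wedge_p$ lifts to $\pi_0T(\cA)$.

(2) If $V$ is unramified, $\THH(\cA)$ is $(-m)$-connective and $p>m$, then $\pi_nT(\cA)\to\pi_n\HH(\cA/V)^\wedge_p$ is bijective for $n\le m$.
\end{lemma}

For a $\THH(V)$-module $X$, the fibre of $X\to X\otimes_{\THH(V)}V$ is $X\otimes_{\THH(V)}\tau_{\ge1}\THH(V)$. In (2), its $p$-completion is $(2p-1-m)$-connective, and $2p-1-m>m$. For (1), write $\THH(\cA)$ as a filtered colimit of perfect modules $X$. The class $y$ comes from one of them, and for perfect $X$ the completed fibre has finite homotopy groups. \qed

\subsection{Models over finitely generated rings}
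Let $\operatorname{char}k=0$. By \cite{To2}, $A$ is the base change of a smooth proper DG algebra $A_R$ over a finitely generated subring $R\subset k$. The $\THH(R)$-module $\THH(A_R)$ is dualizable, hence perfect, hence bounded below. After localizing $R$, we may thus assume that $R$ is smooth over $\Z$ and that, for some $m\ge1$:
\begin{itemize}
\item the modules $\HH_n(A_R/R)$ and $\HH_n(A_R^\op/R)$ are free of finite rank and vanish for $|n|>m$, and the pairing between them is perfect;
\item $\THH(A_R)$ and $\THH(A^\op_R)$ are $(-m)$-connective;
\item all primes $p\le m+1$ are invertible in $R$.
\end{itemize}
We call such an $A_R$ a \emph{good model}. The first two conditions survive base change. So, by enlarging $R$, we may assume that any finite collection of perfect modules, perfect bimodules and homology classes is defined over $R$.

\begin{lemma}\label{kron}
Let $\lambda\in R$. If $\lambda(s)$ lies in the prime field for every closed point $s\in\Spec R$, then $\lambda\in\Q$.
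\end{lemma}

The image of $\Spec R$ contains a dense open subset of $\Spec\Z[\lambda]$, and all closed points of this subset have prime residue fields. This is impossible for transcendental $\lambda$. For algebraic $\lambda$, it means that almost all primes split completely in $\Q(\lambda)$, so $\Q(\lambda)=\Q$ by Chebotarev's theorem. \qed

\section{Rationality}\label{rat}

\subsection{The Cartier map}
Fix a good model and a closed point $s\in\Spec R$, with residue field $\kappa$ of characteristic $p$. A perfect $A_R$-module $M$ defines a functor $\per\kappa\to\per A_\kappa$. Let $\ch(M)\in\HP_0(A_\kappa)$ be the image of $1$ under this functor.

\begin{proposition}\label{cartier}
The spectral sequence $\HH_\bullet(A_\kappa)[t^{\pm1}]\Rightarrow\HP_\bullet(A_\kappa)$ degenerates. There are Frobenius-semilinear bijections
$$
\gamma:\HH_\ev(A_\kappa)\to\HP_0(A_\kappa),\qquad \gamma:\HH_\od(A_\kappa)\to\HP_1(A_\kappa)
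$$
which commute with all endofunctors defined over $R$ and satisfy $\gamma(\eu(M))=\ch(M)$ for $M\in\per A_R$.
\end{proposition}

To prove this, lift $s$ to a map $R\to W=W(\kappa)$, using the smoothness of $R$. For $|n|\le m$, Lemma \ref{lift}(2) and the cyclotomic Frobenius give a map
\begin{multline*}
\gamma:\HH_n(A_W/W)\simeq\pi_nT(A_W)\xrightarrow{\ \varphi\ }\pi_nT(A_W)^{tC_p}\\
\longrightarrow\pi_n\HH(A_W/W)^{tC_p}\simeq\HP_n(A_\kappa).
\end{multline*}
The last isomorphism is \cite[Lemma IV.4.12]{NS}. This map is natural in $W$-linear functors. For $A_W=W$ and $n=0$, it is the Tate-valued Frobenius $W\to\kappa$, $w\mapsto\bar w^p$ \cite[Sections IV.1--IV.2]{NS}. Thus $\gamma$ is semilinear, factors through $\HH_n(A_\kappa)$, and sends $\eu(M)$ to $\ch(M)$.

Do the same for $A^\op$. All the theories involved carry compatible pairings; that of $\pi_\bullet\HH(-/W)^{tC_p}$ takes values in $\kappa[t^{\pm1}]$. Since $\pi_iT(W)=0$ for $0<|i|\le2m$, we get
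$$
\langle\gamma a,\gamma b\rangle=\langle a,b\rangle^p
$$
for all homogeneous $a,b$. The pairing on Hochschild homology is perfect, so $\gamma$ sends a homogeneous basis of $\HH_\bullet(A_\kappa)$ to a system which is linearly independent over $\kappa[t^{\pm1}]$. On the other hand, the spectral sequence bounds the rank of $\HP_\bullet(A_\kappa)$ by $\dim\HH_\bullet(A_\kappa)$. Therefore it degenerates and the system is a basis. Periodicity gives the maps in the statement. \qed

\medskip
By degeneration, $\HP_0(A_\kappa)$ and $\HP_1(A_\kappa)$ carry functorial Hodge filtrations with associated graded spaces $\HH_\ev(A_\kappa)$ and $\HH_\od(A_\kappa)$. The class $\ch(M)$ lies in the $0$-th step, and its symbol is $\eu(M)$.

\subsection{Descent to algebraic numbers}

\begin{proposition}\label{descent}
Let $A$ be smooth and proper over a field $k$ of characteristic zero.

(1) The map $\Lambda(A)\otimes_\Z k\to\HH_0(A)$ is injective.

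(2) The characteristic polynomials of any $f\in E(A)$ on $\HH_\ev(A)$ and $\HH_\od(A)$ belong to $\Q[t]$.

(3) If $k$ is algebraically closed and $f_1,\dots,f_j\in E(A)$, then $\HH_\bullet(A)$ has a graded $\overline\Q$-form preserved by $f_1,\dots,f_j$.
\end{proposition}

Let us prove (1). Choose $M_1,\dots,M_n$ whose Euler classes form a basis of the $k$-span of $\Lambda(A)$. For a perfect $M$, write $\eu(M)=\sum\lambda_i\eu(M_i)$. We must show that $\lambda_i\in\Q$. Take a good model over which the modules and the $\lambda_i$ are defined and the $\eu(M_i)$ are part of a basis. At a closed point $s$, applying $\gamma$ gives $\ch(M)=\sum\lambda_i(s)^p\ch(M_i)$. Passing to symbols, we find $\lambda_i(s)^p=\lambda_i(s)$, and Lemma \ref{kron} applies.

For (2) and (3), it suffices to treat $\HH_\ev$, the odd case being identical. Take a good model over which the functors are defined. Let $x\in\mathrm{Mat}_d(R)^j$ be the tuple of their matrices on $\HH_\ev(A_R/R)$. At a closed point $s$, the tuple of matrices on $\HP_0(A_\kappa)$, in the basis provided by $\gamma$, is the entrywise $p$-th power $x(s)^{(p)}$. Its associated graded for the Hodge filtration is $x(s)$. Hence every coefficient $c$ of a characteristic polynomial satisfies $c(s)^p=c(s)$, and (2) follows from Lemma \ref{kron}.

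Being an associated graded, $x(s)$ lies in the closure of the $GL_d$-orbit of $x(s)^{(p)}$. The two orbits have the same dimension, because the two centralizer algebras do. So $x(s)$ and $x(s)^{(p)}$ are conjugate over $\bar\kappa$.

Let $Z\subset\mathrm{Mat}_{d,\Q}^j$ be the closure of the image of $GL_d\times\Spec R_\Q$. By Rosenlicht's theorem \cite{Ro}, there are a dense invariant open subset $U\subset Z$ and finitely many invariant regular functions $h_i$ on $U$, all defined over $\Q$, which separate geometric orbits. Spread these data out over some $\Z[1/N]$ and localize $R$ so that $x\in U(R)$. Then
$$
h_i(x(s))^p=h_i(x(s)^{(p)})=h_i(x(s))
$$
at all closed points, whence $h_i(x)\in\Q$. The equations $h_i=h_i(x)$ define a non-empty subvariety of $U$ over $\Q$. Any of its $\overline\Q$-points is conjugate to $x$ over $k$.

Thus $\HH_\ev(A)$, as a module over the free algebra on $f_1,\dots,f_j$, descends to $\overline\Q$. A finite dimensional indecomposable module over $\overline\Q$ remains indecomposable over $k$. By the Krull-Schmidt theorem, each direct summand $\HH_{2n}(A)$ descends as well. \qed

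\section{Bounding the denominators}\label{den}

\subsection{Coefficient rings}
Fix a prime $p$. Let $C=\mathbb C_p$, let $O$ be its ring of integers, and normalize the valuation by $\val p=1$. Choose compatible $p$-power roots of $p$ in $O$. In Fontaine's ring $\Ainf$, with its Frobenius $\varphi$ and its map $\theta:\Ainf\to O$, put
$$
\varpi=[p^\flat],\qquad\xi=p-\varpi,\qquad\Phi_r=\varphi(\xi)\varphi^2(\xi)\cdots\varphi^r(\xi),\qquad\Phi_0=1.
$$
The map $\theta_r=\theta\circ\varphi^{-r}$ kills $\varphi^r(\xi)$, and
\begin{equation}\label{vals}
\val\theta_r(\varpi)=p^{-r}\quad(r\ge0),\qquad\val\theta_r(\xi)=p^{-r}\quad(r\ge1).
\end{equation}
By \cite[Section 6]{BMS},
$$
\pi_\bullet T(O)^{hS^1}=\Ainf[u,v]/(uv-\xi),\qquad\pi_\bullet T(O)^{tS^1}=\Ainf[v^{\pm1}],
$$
where $|u|=2$ and $|v|=-2$. The cyclotomic Frobenius is $\varphi$ on $\Ainf$ and sends $v$ to $\varphi(\xi)v$. We may take $v$ as the complex orientation.

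For an $S^1$-equivariant $T(O)$-module $X$, put
$$
N_r(X)=X^{hC_{p^r}},\qquad P_r(X)=\big((X^{tC_p})^\wedge_p\big)^{hC_{p^r}}.
$$
For an $O$-linear category or DG algebra $\cC$, we abbreviate $N_r(T(\cC))$ to $N_r(\cC)$, and likewise for $P_r$. There are lax monoidal transformations
$$
N_r(\cC)\xrightarrow{\ \varphi\ }P_r(\cC)\xleftarrow{\ \can\ }N_{r+1}(\cC),
$$
which agree on the image of $K$-theory. We let $\Ainf$ act on $P_r$ through $\can$.

The Gysin sequence gives $N_r(X)=X^{hS^1}/[p^r](v)$, where $[p^r](v)$ is the $p^r$-series of the formal group law. For bounded below $X$ one has $P_r(X)=X^{tC_{p^{r+1}}}$ \cite[Lemma II.4.1]{NS}. Computing $P_r(O)$ in these two ways shows that $[p^{r+1}](v)$ and $\varphi([p^r](v))$ generate the same ideal of $\Ainf[v^{\pm1}]$. By induction, $[p^r](v)$ is a unit multiple of $\Phi_rv$. So $N_r(O)$ and $P_r(O)$ have no odd homotopy, and
\begin{equation}\label{coeff}
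\pi_0N_r(O)=\Ainf/\xi\Phi_r,\qquad\pi_0P_r(O)=\Ainf/\Phi_{r+1}.
\end{equation}
We map these rings to $O$ by $\theta_r$ and $\theta_{r+1}$, respectively. These maps are compatible with $\varphi$ and $\can$.

\begin{lemma}\label{torsion}
For every $n\ge1$ there is $c$ such that, for all $r\ge0$, the elements $p^{n(r+1)}$ and $\varpi^{c(r+1)}$ vanish in $\pi_0N_r(O/p^n)$.
\end{lemma}

The ring $O/p^n$ is quasiregular semiperfectoid. Hence $D=\pi_0T(O/p^n)^{hS^1}$ coincides with $\pi_0T(O/p^n)^{tS^1}$ and is complete for the multiplicative Nygaard filtration, whose first quotient is $O/p^n$ \cite[Section 7]{BMS}. Moreover, $D$ is a $\delta$-ring \cite[Theorem 13.1]{BS}.

Since $p^n$ vanishes in $\pi_0T(O/p^n)$, it is divisible by $v$. Applying $\varphi$ repeatedly, we get $p^n\in\varphi^i(\xi)D$ for all $i\ge1$. So $p^{n(r+1)}$ is divisible by $\Phi_rv$, which proves the first assertion.

It remains to show that $d=\varphi(\xi)\equiv-\varpi^p$ is nilpotent in $D/p$. Otherwise, some prime ideal $\mathfrak q$ contains $p$ but not $d$. Let $\kappa$ be the perfect closure of the fraction field of $D/\mathfrak q$. The $\delta$-structure gives ring homomorphisms $D\to W(D)\to W(\kappa)$. Write $p^n=dw$. In $W(\kappa)$ the element $d$ is a unit, and the $n$-th Witt coordinate of $w=p^nd^{-1}$ is $\bar d^{\,-p^n}$. This coordinate is the image of some $w_n\in D$, so $1-w_nd^{p^n}\in\mathfrak q$. But $d$ is nilpotent in $O/p^n$, hence lies in the Jacobson radical of $D$. This is a contradiction. \qed

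\subsection{Characters of the generic fibre}
Let $\mathsf H$ be one of the theories $N_r$, $P_r$, $\HH(-/O)$, $\HH(-/O)^\wedge_p$.

\begin{lemma}\label{char}
For $O$-linear categories $\cC$, there are maps
$$
\ch^{\mathsf H}:K_0(\cC[1/p])\to\pi_0\mathsf H(\cC)[1/p]
$$
which are natural in $\cC$ and compatible with external products. They commute with $\varphi$, with $\can$, and with the maps $N_0\to\HH^\wedge_p\leftarrow\HH$. For $\mathsf H=\HH$ one obtains the Euler class.

Write $\ch_r=\ch^{N_r}$. For every $x\in K_0(\cC[1/p])$ there is $c(x)$ such that, for all $r$, the element $\varpi^{c(x)(r+1)}\ch_r(x)$ comes from $\pi_0N_r(\cC)$.
\end{lemma}

Let $\cD_n$ be the bounded derived category of finite $\Z/p^n$-modules. The colimit of the $\cD_n$ is the kernel of $\per\Z\to\per\Z[1/p]$. Denote by $K^{(n)}(\cC)$ and $\mathsf H^{(n)}(\cC)$ the cofibres of the maps induced by $\cC\otimes_\Z\cD_n\to\cC$. The category $\cC\otimes_\Z\cD_n$ is $O/p^n$-linear, so its $\mathsf H$ is killed by a power of $p$, by Lemma \ref{torsion}. Together with localization in $K$-theory, this gives
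\begin{equation}\label{two}
\operatorname{colim}_nK^{(n)}(\cC)=K(\cC[1/p]),\qquad\mathsf H^{(n)}(\cC)[1/p]=\mathsf H(\cC)[1/p].
\end{equation}
The trace maps $K^{(n)}\to\mathsf H^{(n)}$ now define $\ch^{\mathsf H}$. It is natural in $\cC$ and in transformations of $\mathsf H$ that respect the trace. For $\HH$, the second identification is $\HH(\cC)[1/p]=\HH(\cC[1/p])$, so we get the Euler class.

The product of a class in $K^{(n)}(\cC)$ and a class in $K^{(n)}(\cC')$ lies in the total cofibre of a square. This square is obtained by tensoring $\cC\otimes_O\cC'$ with two copies of the arrow $\cD_n\to\per\Z$. Both identifications (\ref{two}) hold for these total cofibres, for the same reasons, and they respect the natural maps from $K^{(n)}(\cC\otimes_O\cC')$ and $\mathsf H^{(n)}(\cC\otimes_O\cC')$. So multiplicativity follows from that of the trace.

Finally, lift $x$ to some $K^{(n)}(\cC)$. The boundary of its trace lies in $\pi_{-1}N_r(\cC\otimes_\Z\cD_n)$. By Lemma \ref{torsion} this group is killed by $\varpi^{c(r+1)}$, with $c$ depending only on $n$. \qed

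\subsection{Shrinking a model}
In this subsection fix $r\ge0$ and $\nu\ge1$. For an equivariant $T(O)$-module $X$, put
$$
Y(X)=\operatorname{fib}\big(\can:N_{r+1}(X)\to P_r(X)\big)/p^\nu.
$$
This is an exact functor to $N_{r+1}(O)$-modules, and it is insensitive to $p$-completion. The obstruction to lifting a class from $\pi_0(P_r(X)/p^\nu)$ to $\pi_0(N_{r+1}(X)/p^\nu)$ lies in $\pi_{-1}Y(X)$. By (\ref{coeff}), $\xi\Phi_{r+1}$ kills $\pi_\bullet Y(X)$. So does $p^{2\nu}$, and therefore so does some power of $\varpi$.

\begin{lemma}\label{kill}
If $X$ is $(-j)$-connective, $j\ge0$, then $\pi_{-1}Y(X)$ and $\pi_{-2}Y(X)$ are killed by $\xi^j$ and by $\xi\varpi^{r+j}$.
\end{lemma}

For bounded below $X$ we have $Y(X)=X_{hC_{p^{r+1}}}/p^\nu$ \cite[Lemma II.4.1]{NS}, which is $(-j)$-connective. So the two groups are killed by $v^j$, and hence by $\xi^j=u^jv^j$.

In the regular local ring $\Z_p[[\varpi]]$, the elements $\xi$ and $p$ generate the maximal ideal $\mathfrak m$, and $\Phi_{r+1}\equiv p^{r+1}\bmod\mathfrak m^{r+2}$. Every monomial of degree $r+j$ in $\xi$ and $p$ is divisible by $\xi^j$ or by $p^{r+1}$. By Nakayama's lemma, $\mathfrak m^{r+j}\subset(\xi^j,\Phi_{r+1})$. Thus $\xi\varpi^{r+j}\in(\xi^j,\xi\Phi_{r+1})$. \qed

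\medskip
Even if $\cA$ is bounded, $T(\cA)$ need not be bounded below. The next result is a substitute for Lemma \ref{kill} in that situation.

\begin{proposition}\label{shrink}
Let $\cA$ be a bounded below DG algebra over $O$. There is a morphism of DG $O$-algebras $\iota:\cA^\circ\to\cA$, independent of $r$ and $\nu$, which is a quasi-isomorphism after inverting $p$ and for which the image of
$$
\iota:\pi_{-1}Y(T(\cA^\circ))\to\pi_{-1}Y(T(\cA))
$$
is killed by $(\xi\varpi^r)^2$.
\end{proposition}

We divide the proof into three steps.

\emph{Step 1.} Choose $h\ge1$ such that $\cA$ is $(-h)$-connective. Form the Rees algebra
$$
\cR=\bigoplus_{0\le l<2h}Oz^l\ \oplus\ \bigoplus_{l\ge2h}\cA z^l\ \longrightarrow\ \cA[z],
$$
with $z$ of weight one and degree zero. Define $\iota:\cA^\circ\to\cA$ as the base change of this map along $O[z]\to O$, $z\mapsto p$. It becomes a quasi-isomorphism after inverting $p$, since $\cR\to\cA[z]$ does so after inverting $z$.

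Let $\Sph$ be the sphere spectrum. The relative theory $\THH(\cR/\Sph[z])$ is graded by weight. Let $F_l$ be the $p$-completion of its component of weight $l$. Then $F=\bigoplus_{l\ge0}F_l$ is an equivariant graded $T(O)[z]$-module, with a map $F\to T(\cA)[z]$. Equivalently, we have a sequence $F_0\to F_1\to\cdots$ mapping to $T(\cA)$.

The quotient $\cR/z$ consists of $O$ in weight $0$ and the $(-h)$-connective cone of $O\to\cA$ in weight $2h$. The weight $l$ part of a tensor power of $\cR$ over $\Sph[z]$ therefore has a finite filtration by tensor products of copies of $O$ and at most $l/2h$ copies of this cone. Passing to the cyclic bar construction, we see that
\begin{equation}\label{conn}
F_l\ \text{ is }\ (-\lfloor l/2\rfloor)\text{-connective}.
\end{equation}

\emph{Step 2.} Put $\Sph_\infty=\Sph[z^{1/p^\infty}]$ and map it to $O$ using the chosen roots of $p$. For $O$-algebras, $\THH(-)\to\THH(-/\Sph_\infty)$ is an equivariant $p$-adic equivalence \cite[Proposition 11.7]{BMS}. The resulting image of $z$ in $\pi_0T(O)^{hS^1}$ has compatible $p$-power roots which lift the chosen roots of $p$. So it equals $\varpi$.

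For a $T(O)[z]$-module $G$, write
$$
\overline G=G\otimes_{T(O)[z]}T(O)=G/(z-\varpi).
$$
Base change for relative $\THH$ gives
$$
\THH(\cA^\circ/\Sph_\infty)=\THH(\cR/\Sph[z])\otimes_{\THH(O)[z]}\THH(O/\Sph_\infty),
$$
and similarly for $\cA[z]$. Therefore $T(\cA^\circ)\to T(\cA)$ is the $p$-completion of the map $\overline F\to\overline{T(\cA)[z]}=T(\cA)$.

\emph{Step 3.} Fix $L\ge1$. The map of sequences $F_l\to T(\cA)$ factors through the sequence $F_{2l}$. Truncating, we get maps of graded $T(O)[z]$-modules
$$
F\longrightarrow G'=\bigoplus_{l<2L}F_l\longrightarrow G''=\bigoplus_{l<L}F_{2l}\longrightarrow T(\cA)[z]/z^L.
$$
In weight $l<L$, the middle arrow is $z^l:F_l\to F_{2l}$. After specialization at $z=\varpi$, the composite is $\iota$ followed by the reduction $T(\cA)\to T(\cA)/\varpi^L$. The sums $G'$ and $G''$ are finite, so $Y$ commutes with them.

Put $\beta=\xi\varpi^r$. By (\ref{conn}) and Lemma \ref{kill}, $\beta\varpi^l$ kills $\pi_{-1}$ and $\pi_{-2}$ of both $Y(F_l)$ and $Y(F_{2l})$.

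Let $o\in\pi_{-1}Y(\overline F)$. The boundary of its image in $\pi_{-1}Y(\overline{G'})$ is a tuple
$$
(x_l)\in\bigoplus_{l<2L}\pi_{-2}Y(F_l)
$$
killed by $z-\varpi$. Thus $zx_{l-1}=\varpi x_l$ for $0<l<2L$. For $l<L$ we obtain
$$
\beta z^lx_l=\beta\varpi^lx_{2l}=0.
$$
So the image of $\beta o$ in $\pi_{-1}Y(\overline{G''})$ has zero boundary, and it comes from a tuple $(w_l)\in\bigoplus_{l<L}\pi_{-1}Y(F_{2l})$. The image of this tuple in $\pi_{-1}Y(T(\cA)/\varpi^L)$ is the sum of the images of the elements $\varpi^lw_l$, each of which is killed by $\beta$.

We conclude that $\beta^2\iota(o)$ is divisible by $\varpi^L$ in $\pi_{-1}Y(T(\cA))$. Since $L$ is arbitrary and $\varpi$ acts nilpotently, $\beta^2\iota(o)=0$. \qed

\subsection{The estimate}
Let $V$ be either $O$ or the ring of integers of a finite extension of $\Q_p$. Let $A$ be smooth and proper over $V[1/p]$. By a \emph{paired model} of $A$ over $V$ we mean:
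\begin{itemize}
\item DG $V$-algebras $\cB$ and $\cA$, with $\cA$ perfect as a complex;
\item a left $\cB\otimes_V\cA$-module $U$, perfect over $V$;
\item morphisms $s:A\to\cB[1/p]$ and $i:A^\op\to\cA[1/p]$ in the homotopy category of DG algebras, along which $U[1/p]$ restricts to the diagonal bimodule $A$.
\end{itemize}
The module $U$ defines a functor $\per(\cB\otimes_V\cA)\to\per V$. Hence it defines a pairing $\langle\,,\,\rangle$ between $\cB$ and $\cA$ in each of our theories. Along $s$ and $i$, this functor restricts to the one defining the pairing of $A$. Paired models are stable under base change.

\begin{lemma}\label{model}
Every smooth proper DG algebra over a finite extension of $\Q_p$ has a paired model.
\end{lemma}

By \cite[Section 2]{TV}, $A$ is homotopically finitely presented. That is, it is a homotopy retract $A\xrightarrow{s}B\to A$ of a DG algebra $B$ which is free on homogeneous generators $x_1,\dots,x_n$, with $dx_j$ a polynomial in $x_1,\dots,x_{j-1}$. As $B$ is cofibrant, the left $B$-module $A$ is quasi-isomorphic to its homology, equipped with a suitable strict action of $B$.

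Choose a graded $V$-lattice $U$ in this homology. Multiply $x_1,\dots,x_n$ successively by large powers of $p$, so that each $x_j$ preserves $U$ and each $dx_j$ has coefficients in $V$. Let $\cB$ be the $V$-algebra they generate. The standard two-term resolution over a free algebra shows that $U$ is perfect over $\cB$. Hence $\cA=\mathbf R\End_\cB(U)$ is perfect over $V$, and $\cA[1/p]=\mathbf R\End_B(A)$. Take for $i$ the natural map $A^\op=\mathbf R\End_A(A)\to\mathbf R\End_B(A)$. \qed

\medskip
Given a paired model, call $y\in\HH_0(A^\op)$ \emph{liftable} if the image of $i(y)$ in $\pi_0\HH(\cA/V)^\wedge_p[1/p]$ comes from $\pi_0T(\cA)$.

\begin{proposition}\label{estimate}
Let $A$ be a smooth proper DG algebra over $C$ with a paired model over $O$. There is a real number $b$ such that
$$
\val\langle\eu(M),y\rangle\ge-b
$$
for all $M\in\per A$ and all liftable $y$. If $T(\cA)$ is $(-m)$-connective, $m\ge0$, one can take $b=m/(p-1)$.
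\end{proposition}

To avoid questions of convergence, we work modulo all powers of $p$ at once. For a spectrum $Z$, put $\tilde\pi Z=\prod_{\nu\ge1}\pi_0(Z/p^\nu)$, and let $\tilde O=\prod_\nu O/p^\nu$. The field $C$ embeds into $\tilde O[1/p]$, and its intersection with the image of $\tilde O$ is $O$.

Fix $M$, and let $x\in K_0(\cB[1/p])$ be the image of its class under $s$. Define
$$
\ell_r:\tilde\pi N_r(\cA)\to\tilde O[1/p],\qquad\ell_r(w)=\theta_r\langle\ch_r(x),w\rangle.
$$
Lemma \ref{char} gives these maps three properties.
\begin{itemize}
\item[(a)] If $w_0\in\pi_0T(\cA)$ lifts $y$, then $\ell_0(w_0)=\langle\eu(M),y\rangle$.
\item[(b)] $\theta_r(\varpi)^{c(x)(r+1)}\ell_r(w)$ lies in the image of $\tilde O$.
\item[(c)] If $\can(w')=\beta\varphi(w)$ in $\tilde\pi P_r(\cA)$, with $\beta\in\Ainf$, then $\ell_{r+1}(w')=\theta_{r+1}(\beta)\ell_r(w)$.
\end{itemize}
Here (c) follows from $\can(\ch_{r+1}(x))=\varphi(\ch_r(x))$ and the multiplicativity of $\can$ and $\varphi$.

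We will find nonzero $\alpha_r\in O$, independent of $M$, with $b=\sum_r\val\alpha_r<\infty$ and with the following property:
\begin{equation}\label{step}
\begin{gathered}
\text{for each }w\in\tilde\pi N_r(\cA)\text{ there is }w'\in\tilde\pi N_{r+1}(\cA)\\
\text{such that }\ell_{r+1}(w')=\alpha_r\ell_r(w).
\end{gathered}
\end{equation}
This is enough. Indeed, start with $w_0$ and apply (\ref{step}) $r$ times. By (a), (b) and (\ref{vals}),
$$
\val\langle\eu(M),y\rangle\ge-b-c(x)(r+1)p^{-r}.
$$
The term depending on $M$ disappears as $r\to\infty$.

If $T(\cA)$ is $(-m)$-connective, then $\xi^m\varphi(w)$ lies in the image of $\can$ by Lemma \ref{kill}. By (c), we can take $\alpha_r=\theta_{r+1}(\xi)^m$, and then $b=m/(p-1)$.

In general, take $\iota:\cA^\circ\to\cA$ from Proposition \ref{shrink}. Since $A$ is smooth, its diagonal has a class in $K_0(A\otimes A^\op)$. Let $e$ be the image of this class under $s\otimes i$ in
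$$
K_0\big((\cB\otimes\cA)[1/p]\big)=K_0\big((\cB\otimes\cA^\circ)[1/p]\big).
$$
Contracting the last two factors of $e\otimes x$, by means of $\iota$ and $U$, gives $x$. This is the identity $M\otimes_AA=M$, pushed forward along $s$.

Choose $e_r\in\pi_0N_r(\cB\otimes\cA^\circ)$ lifting $\varpi^{c(e)(r+1)}\ch_r(e)$. For $w\in\tilde\pi N_r(\cA)$, contract the first two factors of $w\otimes e_r$ to obtain $w^\circ\in\tilde\pi N_r(\cA^\circ)$. The full contraction of $w\otimes e_r\otimes\ch_r(x)$ can be computed in either order, and by Lemma \ref{char} this yields
$$
\ell_r(\iota w^\circ)=\theta_r(\varpi)^{c(e)(r+1)}\ell_r(w).
$$
By Proposition \ref{shrink}, the element $(\xi\varpi^r)^2\varphi(\iota w^\circ)=(\xi\varpi^r)^2\iota\varphi(w^\circ)$ equals $\can(w')$ for some $w'$. By (c), property (\ref{step}) holds with
$$
\alpha_r=\theta_r(\varpi)^{c(e)(r+1)}\,\theta_{r+1}(\xi\varpi^r)^2,\qquad
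\val\alpha_r=\Big(c(e)+\frac2p\Big)\frac{r+1}{p^r}.
$$
These valuations are summable and do not depend on $M$. \qed

\section{Integral Hirzebruch-Riemann-Roch theorem}

\subsection{The lattice of Euler classes}
Let us prove Theorem 1. Injectivity is Proposition \ref{descent}(1). Choose $M_1,\dots,M_n$ whose Euler classes form a basis of $\Lambda(A)\otimes\Q$. They are linearly independent over $k$. By non-degeneracy, there are $y_1,\dots,y_n\in\HH_0(A^\op)$ with $\langle\eu(M_j),y_i\rangle=\delta_{ij}$. For every perfect $M$,
$$
\eu(M)=\sum_iq_i(M)\,\eu(M_i),\qquad q_i(M)=\langle\eu(M),y_i\rangle\in\Q.
$$
It suffices to bound the denominators of the $q_i(M)$.

Fix a good model $A_R$ over which the $y_i$ are defined, a prime $p$, and an embedding $R\to C$. Each $M$ is defined over a finitely generated extension of the fraction field of $R$, and the embedding extends to this field. So the rational number $q_i(M)$ equals $\langle\eu(M_C),y_i\rangle$ for some perfect module $M_C$ over $A_C=A_R\otimes_RC$. We now choose the embedding suitably.

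Suppose first that $p$ is not invertible in $R$, which is the case for almost all $p$. Then $p>m+1$. Take a closed point of $\Spec R$ with residue field $\kappa$ of characteristic $p$, and put $W=W(\kappa)$. The domain $R$ embeds into its completed local ring $W[[t_1,\dots,t_e]]$. Since $R$ is countable, Baire's theorem provides a point of $(pW)^e$ at which no nonzero element of $R$ vanishes. This gives an embedding $R\to W\subset O$.

The triple $(A_O,A_O^\op,A_O)$ is a paired model of $A_C$, and $T(A_O^\op)$ is $(-m)$-connective. The $y_i$ are liftable by Lemma \ref{lift}(2). Proposition \ref{estimate} gives
$$
\val q_i(M)\ge-\frac m{p-1}>-1.
$$
As $q_i(M)$ is rational, it is $p$-integral.

For each of the finitely many remaining primes, embed $R$ into a finite extension of $\Q_p$. Lemma \ref{model} gives a paired model over its ring of integers. By Lemma \ref{lift}(1), the classes $p^ay_i$ are liftable for some $a$. After base change to $O$, Proposition \ref{estimate} bounds $\val q_i(M)$ from below, uniformly in $M$.

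Thus all the $q_i(M)$ have a common denominator, and Theorem 1 follows. \qed

\medskip
Now apply Theorem 1 to $A^\op\otimes A$. By (\ref{conv}), the ring $E(A)$ is finitely generated as an abelian group; it is also torsion-free. So the eigenvalues of its elements are algebraic integers. Together with Proposition \ref{descent}(2), this proves the first assertion of Theorem 2. The second holds because the unit group of $E(A)$ acts faithfully on $E(A)\simeq\Z^N$ by left multiplication. \qed

\subsection{The unimodular lattice}\label{uni}
Let us prove Theorem 3. Given $A_1,\dots,A_j$, put $A'=A_1\times\dots\times A_j\times k$, $V=\HH_\bullet(A')$ and $E=E(A')$. The space $V$ is the orthogonal sum of the $\HH_\bullet(A_i)$ and a line $k\cdot1$, with $(1,1)=1$. The ring $E$ contains the projectors onto these summands, and all operators induced by functors between the factors. In particular, every Euler class has the form $f(1)$ with $f\in E$. It therefore suffices to find an $E$-stable self-dual graded lattice in $V$ which contains $1$.

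\emph{Step 1: a form over a number field.} Since $E$ is finitely generated, Proposition \ref{descent}(3) gives an $E$-stable graded $\overline\Q$-form $V_0\subset V$. Call a degree zero bilinear form on $V$ \emph{admissible} if it satisfies the two identities of Lemma \ref{adj}, with the same $f^*$ and $\sigma$. In a basis of $V_0$, these are linear conditions with coefficients in $\overline\Q$. They have the non-degenerate solution $(\,,\,)$ over $k$. Hence there is a non-degenerate admissible form $B$ which is $\overline\Q$-valued on $V_0$.

Write $B(x,y)=(gx,y)$. For $f\in E$,
$$
(gfx,y)=B(x,f^*y)=(gx,f^*y)=(fgx,y),
$$
so $g$ commutes with $E$. For $x$ of degree $n$,
$$
(gx,y)=(-1)^nB(\sigma y,x)=(-1)^n(\sigma gy,x)=(x,gy),
$$
so $g$ is self-adjoint. Choose a square root $h$ of $g$ which is a polynomial in $g$. Then $(hx,hy)=B(x,y)$. Thus $hV_0$ is an $E$-stable graded $\overline\Q$-form on which $(\,,\,)$ itself is $\overline\Q$-valued. Its component in $k\cdot1$ is $\overline\Q\cdot1$, because $(1,1)=1$.

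Choose a homogeneous basis of $hV_0$ containing $1$. The Gram matrix and the matrices of generators of $E$ have entries in a number field $K$. Let $V_K$ be the $K$-span of the basis, and $\fo$ the ring of integers of $K$.

\emph{Step 2: a self-dual lattice.} As $E$ is finitely generated, $V_K$ contains an $E$-stable graded $\fo$-lattice $L$. Put
$$
L^\#=\{y\in V_K\mid(L,y)\subset\fo\}.
$$
Since $\sigma L=L$, Lemma \ref{adj} shows that $L^\#$ is also $\{y\mid(y,L)\subset\fo\}$. The same lemma then shows that $L^\#$ is $E$-stable, and it follows that $L^{\#\#}=L$.

The lattices $L$ and $L^\#$ differ at finitely many primes. Pass to a quadratic extension of $K$ ramified at all of them. Then every prime $\mathfrak p$, with uniformizer $\pi$, admits a basis $e_i$ such that
$$
L_{\mathfrak p}=\bigoplus\fo_{\mathfrak p}e_i,\qquad L^\#_{\mathfrak p}=\bigoplus\pi^{2n_i}\fo_{\mathfrak p}e_i,\qquad n_i\in\Z.
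$$
Define
$$
H=\sum_{\mathfrak a}\big(\mathfrak aL\cap\mathfrak a^{-1}L^\#\big),
$$
the sum being over all nonzero fractional ideals. This module is graded and $E$-stable. Since $\min_t\max(t,2n_i-t)=n_i$, we have $H_{\mathfrak p}=\bigoplus\pi^{n_i}\fo_{\mathfrak p}e_i$. In particular, $H$ is a lattice. Its dual is given locally by
$$
H^\#_{\mathfrak p}=\bigcap_{t\in\Z}\big(\pi^{-t}L^\#_{\mathfrak p}+\pi^tL_{\mathfrak p}\big)=\bigoplus\pi^{n_i}\fo_{\mathfrak p}e_i,
$$
because $\max_t\min(2n_i-t,t)=n_i$. Thus $H^\#=H$.

Finally, the component of $H$ in $K\cdot1$ is a fractional ideal equal to its own inverse, so it is $\fo\cdot1$. The components of $H$ in the spaces $\HH_\bullet(A_i)$ are the required lattices. \qed

\section{Examples}\label{examples}

\subsection{A proper DG algebra which is not smooth}
Formula (\ref{hrr}) holds for all proper DG algebras, but Theorem 1 does not. Let $X$ be an elliptic curve, and let $A$ be the endomorphism DG algebra of a generator of the perfect complexes on $X\times\Spec k[\epsilon]/\epsilon^2$. Then $A$ is proper.

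A class $\eta\in H^1(X,\mathcal O_X)$ defines a line bundle with transition functions $1+\epsilon\eta$. The K\"unneth component of its Euler class in
$$
H^1(X,\mathcal O_X)\otimes\HH_1(k[\epsilon]/\epsilon^2)
$$
is, up to sign, the corresponding component $\eta\otimes d\epsilon$ of $d\log(1+\epsilon\eta)$. So $\Lambda(A)$ maps onto the additive group of $k$ and is not finitely generated. In particular, no lattice as in Theorem 3 contains it.

\subsection{Complex multiplication}
Let $X$ be an elliptic curve with an automorphism of order $4$. This automorphism acts on the line $\HH_1(X)=H^0(X,\Omega^1_X)$ by a primitive fourth root of unity. Hence Theorem 2 does not hold for the individual groups $\HH_n$, and the ring $\fo$ of Theorem 3 must contain $\Z[\sqrt{-1}]$.

\begin{thebibliography}{BCM}

\bibitem[BCM]{BCM} B. Bhatt, D. Clausen, A. Mathew, \emph{Remarks on $K(1)$-local $K$-theory}, Selecta Math. 26 (2020).

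\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[Bl]{Bl} A. Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. 152 (2016).

\bibitem[BGT]{BGT} A. Blumberg, D. Gepner, G. Tabuada, \emph{A universal characterization of higher algebraic K-theory}, Geom. Topol. 17 (2013); \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. 260 (2014).

\bibitem[Ef]{Ef} A. Efimov, \emph{Rigidity of the category of localizing motives}, arXiv:2510.17010.

\bibitem[Ka]{Ka} D. Kaledin, \emph{Spectral sequences for cyclic homology}, in: Algebra, Geometry, and Physics in the 21st Century, Birkh\"auser, 2017.

\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).

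\bibitem[LM]{LM} A. Lindenstrauss, I. Madsen, \emph{Topological Hochschild homology of number rings}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[Lu]{Lu} V. Lunts, \emph{Lefschetz fixed point theorems for Fourier-Mukai functors and DG algebras}, J. Algebra 356 (2012).

\bibitem[Ma]{Ma} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).

\bibitem[Mat]{Mat} K. Matsumoto, \emph{$p$-adic periods of categories}, arXiv:2612.21650.

\bibitem[MW]{MW} S. Meyer, F. Wagner, \emph{$q$-Hodge complexes and refined $\mathrm{TC}^-$}, arXiv:2410.23115.

\bibitem[NS]{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Og]{Og} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in: Lecture Notes in Math. 900, Springer, 1982.

\bibitem[Or]{Or} D. Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).

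\bibitem[Pe]{Pe} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi-Yau categories}, Compos. Math. 158 (2022).

\bibitem[Po]{Po} A. Polishchuk, \emph{Homogeneity of cohomology classes associated with Koszul matrix factorizations}, arXiv:1409.7115.

\bibitem[Ro]{Ro} M. Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci. 35 (1963).

\bibitem[Se]{Se} J.-P. Serre, \emph{On the mod $p$ reduction of orthogonal representations}, in: Lie Groups, Geometry, and Representation Theory, Birkh\"auser, 2018.

\bibitem[Sh]{Sh} D. Shklyarov, \emph{Hirzebruch-Riemann-Roch theorem for DG algebras}, arXiv:0710.1937.

\bibitem[Ta]{Ta} G. Tabuada, \emph{Finite generation of the numerical Grothendieck group}, arXiv:1704.06252.

\bibitem[To1]{To1} B. To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

\bibitem[To2]{To2} B. To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. 40 (2008).

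\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Za]{Za} A. Zalesskii, \emph{On a problem of Kaplansky}, Soviet Math. Dokl. 13 (1972).

\end{thebibliography}

\end{document}
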